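\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cN{\mathcal{N}}
\newcommand\sfG{\mathsf{G}}
\newcommand\sfH{\mathsf{H}}
\newcommand\sfP{\mathsf{P}}
\newcommand\sfS{\mathsf{S}}
\newcommand\sfV{\mathsf{V}}
\newcommand\sfZ{\mathsf{Z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Convex equations measurable in time]{On convex fully nonlinear parabolic equations which are only measurable in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

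\begin{abstract}
We prove that solutions of uniformly parabolic equations which are convex in the Hessian, VMO in $x$, and only measurable in $t$ have H\"older continuous gradients with an exponent, $1/(70d^{2})$, that is independent of the ellipticity constant. No exponent above $1/3$ has this property if $d\geq2$. In particular, the Evans--Krylov theorem and the $W^{1,2}_{p}$-estimates, $p>6$, fail for such equations already in the plane.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this article is the equation
\begin{equation}\label{eq}
\partial_{t}u(t,x)=F(D^{2}u(t,x),t,x)+f(t,x),\qquad x\in\bR^{d},
\end{equation}
when $F$ has no regularity in $t$. Let $\cS$ be the space of symmetric $d\times d$ matrices and fix $\delta\in(0,1)$. We use two conditions.

$({\rm H}_{1})$ $F(u'',t,x)$ is measurable in $(t,x)$, $F(0,t,x)=0$, and for all $u''\in\cS$ and $\xi\in\bR^{d}$
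$$
\delta|\xi|^{2}\leq F(u''+\xi\xi^{*},t,x)-F(u'',t,x)\leq\delta^{-1}|\xi|^{2}.
$$

$({\rm H}_{2})$ $F(u'',t,x)$ is convex in $u''$.

Let $B_{r}(x)$ be the open ball of radius $r$ centered at $x$, and set
$$
Q_{r}(t,x)=(t-r^{2},t)\times B_{r}(x),\quad B_{r}=B_{r}(0),\quad Q_{r}=Q_{r}(0,0).
$$
By $\partial'$ we denote the parabolic boundary, by $\ell$ affine functions of $x$, and by $W^{1,2}_{p}$ the space of functions with $u,Du,D^{2}u,\partial_{t}u\in L_{p}$. The following assumption, with a parameter $\theta>0$, restricts only the oscillation of $F$ in $x$.

\begin{assumption}\label{vmo}
There is $R_{0}\in(0,1]$ such that to each cylinder $Q_{r}(t_{0},x_{0})\subset Q_{1}$ with $r\leq R_{0}$ there corresponds a function $\bar F(u'',t)$ satisfying $({\rm H}_{1})$ and $({\rm H}_{2})$ for which
$$
\int_{Q_{r}(t_{0},x_{0})}\beta\,dx\,dt\leq\theta r^{d+2},\qquad
\beta(t,x):=\sup_{u''\neq0}\frac{|F(u'',t,x)-\bar F(u'',t)|}{|u''|}.
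$$
\end{assumption}

The point of our first theorem is that its exponent does not involve $\delta$.

\begin{theorem}\label{thm1}
Let
$$
0<\alpha\leq\frac{1}{70d^{2}},\qquad p\geq\frac{d+2}{1-\alpha}.
$$
There is $\theta=\theta(d,\delta)>0$ with the following property. Suppose that $F$ satisfies $({\rm H}_{1})$ and Assumption \ref{vmo}, $f\in L_{p}(Q_{1})$, and $u\in W^{1,2}_{d+1}(Q_{1})$ solves \eqref{eq}. Then for $(t,x),(s,y)\in Q_{1/2}$
\begin{equation}\label{main}
|Du(t,x)-Du(s,y)|\leq N\big(|x-y|+|t-s|^{1/2}\big)^{\alpha}\big(\sup_{Q_{1}}|u|+\|f\|_{L_{p}(Q_{1})}\big),
\end{equation}
where $N=N(d,\delta,\alpha,p,R_{0})$.
\end{theorem}

The second theorem shows that the regularity provided by convexity stops well short of bounded second derivatives.

\begin{theorem}\label{thm2}
Let $d=2$ and $\alpha\in(1/3,1)$. There exist $\delta\in(0,1)$, an operator
$$
F(u'',t)=\max\big\{a^{ij}(t)u''_{ij},\ b^{ij}(t)u''_{ij}-c(t)\big\},\qquad c\geq0,
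$$
satisfying $({\rm H}_{1})$ and $({\rm H}_{2})$, and a function $u\in C(\bar Q_{1})$ such that

(i) $a,b,c$ are piecewise constant, with jumps accumulating only at $t=0$;

(ii) $u$ is convex in $x$, $D^{2}u$ is continuous for $t<0$, and $\partial_{t}u=F(D^{2}u,t)$ in $Q_{1}$;

(iii) for every $r\in(0,1)$
$$
\sup_{-r^{2}<t<0}[Du(t,\cdot)]_{C^{\alpha}(B_{r})}=\infty,
$$
and $D^{2}u\notin L_{p}(Q_{r})$ if $p>4/(1-\alpha)$.
\end{theorem}

Thus there are no interior $W^{1,2}_{p}$-estimates for any $p>6$. The operator in Theorem \ref{thm2} is not homogeneous in $u''$. For homogeneous operators we obtain the following.

\begin{theorem}\label{thm3}
Let $d=2$. There exist $\delta,\nu\in(0,1)$, operators
$$
F_{n}(u'',t)=\max\big\{a_{n}^{ij}(t)u''_{ij},\ b_{n}^{ij}(t)u''_{ij}\big\}
$$
with piecewise constant coefficients satisfying $({\rm H}_{1})$, and solutions $u_{n}$ of $\partial_{t}u_{n}=F_{n}(D^{2}u_{n},t)$ in $Q_{1}$ such that $D^{2}u_{n}\in C(\bar Q_{1})$, $|u_{n}|\leq1$, and
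$$
\osc_{B_{1/n}}D^{2}u_{n}(0,\cdot)\geq\nu,\qquad n=1,2,\dots
$$
\end{theorem}

Both examples extend to $d\geq3$ if one adds to $F$ the Laplacian in the remaining variables.

For convex $F$ depending only on $u''$, the theorem of Evans \cite{Ev82} and Krylov \cite{Kr87} gives interior $C^{2+\alpha}$-estimates. The Sobolev space theory of Caffarelli \cite{CC95} and Wang \cite{Wa92} rests on it. So does the theory of Dong, Krylov, and Li \cite{DKL} for positive homogeneous convex operators which are VMO in $(t,x)$. For linear equations no regularity in $t$ is needed \cite{Kr07}, and \cite[Section 1]{DKL} poses the problem of whether nonlinear operators that are only measurable in $t$ can be treated as well. See \cite{Do20} for a survey.

The following was known for such operators. If $d=1$ and $F=F(u'',t)$, then $D^{2}u$ satisfies a divergence form equation and is H\"older continuous, a fact going back to Kruzhkov \cite{Kru67}. In any dimension Bernstein's method bounds the pure second derivatives from one side (see Kovats \cite{Ko02}). The usual bound from the other side needs an estimate of $\partial_{t}u$, which comes from differentiating the equation in $t$. Krylov \cite{Kr14,Kr18} established $C^{1+\alpha}$-regularity for equations measurable in $t$ and VMO in $x$, without convexity, with an exponent that depends on $\delta$. Without convexity this dependence cannot be avoided: for every $\alpha\in(0,1)$ Nadirashvili and Vl\u{a}du\c{t} \cite{NV13} found a uniformly elliptic equation $F(D^{2}u)=0$ in $\bR^{5}$ with a solution homogeneous of degree $1+\alpha$.

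Theorem \ref{thm1} shows that convexity removes the dependence on $\delta$. Theorems \ref{thm2} and \ref{thm3} answer the question of \cite{DKL} in the negative as far as the Evans--Krylov theorem is concerned, and they do so in the lowest possible dimension. In the plane, equations $\partial_{t}u=F(D^{2}u)$ have classical solutions even without convexity \cite{An04}, so the singularities are caused by the dependence on $t$ alone. The known limitations of the Evans--Krylov theorem for autonomous Bellman equations \cite{FR26} concern third derivatives.

\begin{remark}
For Bellman's operator $F=\sup_{\omega}a^{ij}(\omega,t,x)u''_{ij}$, Assumption \ref{vmo} holds if in every small cylinder the mean value of $\sup_{\omega}|a(\omega,t,x)-\bar a(\omega,t)|$ is small for a suitable elliptic $\bar a$. The matrices $\bar a(\omega,t)$ need only be measurable in $t$.
\end{remark}

\begin{remark}
Two questions are left open. First, for $d\geq2$ we only locate the best $\delta$-independent exponent between $1/(70d^{2})$ and $1/3$. Second, Theorem \ref{thm3} shows that the method of \cite{DKL} does not extend to homogeneous operators measurable in $t$, but it does not exclude $W^{1,2}_{p}$-estimates for them.
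\end{remark}

\begin{remark}
Here are the two main ideas. Blow-up limits of solutions are convex in $x$, and a limit of almost linear growth looks like a cone in suitable affine coordinates. Convexity of $F$ makes the tip of such a cone rise much faster than its distant parts. Convexity of the solution makes this impossible over a long time, however degenerate $F$ is in these coordinates.

In the examples, a diffusion acting almost only along one axis creates a corner across this axis and a jump of the second derivative along it. The result has height $\sigma^{2}$ on a rectangle of size $\sigma\times\sigma^{2}$. Repeating this with the axes interchanged gives height $\sigma^{4}$ on a square of side $\sigma^{3}$, whence the exponent $4/3=1+1/3$.

We borrow several tools. The affine normalization is modeled on the theory of the Monge--Amp\`ere equation \cite{Ca90}, and the variation of $\log\det$ in Lemma \ref{lem-mu} is that of Kiefer and Wolfowitz \cite{KW60}. The blow-up and perturbation arguments of Section \ref{sec3} follow \cite{Si97} and \cite{CC95}.
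\end{remark}

The article is arranged as follows. Section \ref{sec2} contains a Liouville theorem, from which Theorem \ref{thm1} is derived in Section \ref{sec3}. In Section \ref{sec4} we produce corners by degenerate flows in the plane, and in Section \ref{sec5} we iterate this to prove Theorems \ref{thm2} and \ref{thm3}. We use without further reference the parabolic Aleksandrov estimate, the Krylov--Safonov theorem, and the classical solvability theory for convex equations that are regular in $t$; see \cite{Kr87}.

\section{A Liouville theorem for convex solutions}\label{sec2}

Let $\Phi(u'',t)$ be a continuous function on $\cS\times(-\infty,0]$ which is convex in $u''$ and satisfies $\Phi(0,t)=\Phi(u'',0)=0$. Assume that for every nonzero $u''\geq0$
\begin{equation}\label{Phi}
\Phi(u'',t)\geq0,\qquad\lim_{t\to-\infty}\Phi(u'',t)=\infty.
\end{equation}
The model is $\Phi(u'',t)=\int_{t}^{0}F(u'',s)\,ds$. In that case the functions
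\begin{equation}\label{parab}
P(t,x)=\tfrac12u''_{ij}x^{i}x^{j}+\ell(x)-\Phi(u'',t)
\end{equation}
solve $\partial_{t}P=F(D^{2}P,t)$. We call a continuous function $w$ on $(-\infty,0]\times\bR^{d}$ a \emph{$\Phi$-solution} if, for any $P$ of the form \eqref{parab}, any $s<0$, and any bounded domain $\cD$, each of the inequalities $w\leq P$ and $w\geq P$ holds in $[s,0]\times\bar\cD$ once it holds on $\partial'((s,0)\times\cD)$. This notion is preserved, with a new $\Phi$, by invertible linear changes of $x$, addition of affine functions of $x$, and multiplication by positive constants.

In this section and the next, $\alpha_{0}=1/(68d^{2})$.

\begin{theorem}\label{liouville}
Let $w$ be a $\Phi$-solution which is convex in $x$, nondecreasing in $t$, and satisfies $w(0,x)\leq N(1+|x|)^{1+\alpha_{0}}$. Then $w$ is affine in $x$ and independent of $t$.
\end{theorem}

The coordinates for the proof are provided by the following lemma, which will be applied to the Legendre transform of $w(0,\cdot)$.

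\begin{lemma}\label{lem-mu}
Let $1\leq k\leq d$, $K=68k$, and $q=1+1/\alpha_{0}$. Let $v:\bR^{k}\to(0,\infty]$ be lower semicontinuous and finite on a nonempty open set. Assume that $v(p)\geq c(1+|p|^{q})$ for some $c>0$. Then, after an affine change of $p$ and a multiplication of $v$ by a positive constant, the following holds.

(i) $v(p)\geq V(p):=1+\frac K2(|p|^{2}-k)$ for all $p$.

(ii) With $\Gamma=\{v=V\}$ and $r=(1-2/K)/\sqrt k$,
$$
\sup_{p\in\Gamma}\,[p\cdot x-v(p)]\geq r|x|-2,\qquad x\in\bR^{k}.
$$
\end{lemma}

\begin{proof}
For probability measures $\mu$ on $\bR^{k}$ with $\int v\,d\mu<\infty$, consider
$$
\mathcal J(\mu)=\frac{(\det\Cov\mu)^{K/2}}{\int v\,d\mu},
$$
where $\Cov\mu$ is the covariance matrix. Its supremum is positive. The numerator is at most $N(\int v\,d\mu)^{Kk/q}$, and $Kk<q$. Hence $\int v\,d\mu$ and the $q$-th moments are bounded along a maximizing sequence. Since $q>2$ and $v$ is lower semicontinuous, a maximizer $\mu$ exists. We normalize so that
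$$
\int p\,d\mu=0,\qquad\Cov\mu=I,\qquad\int v\,d\mu=1.
$$

(i) Let $v(p)<\infty$. The measure $\mu_{\eps}=(1-\eps)\mu+\eps\delta_{p}$ has covariance $(1-\eps)(I+\eps pp^{*})$. The derivative of $\log\mathcal J(\mu_{\eps})$ at $\eps=0$ is therefore $\frac K2(|p|^{2}-k)-(v(p)-1)$. It is nonpositive, which is (i). Since $\int(v-V)\,d\mu=0$, the measure $\mu$ is concentrated on $\Gamma$.

(ii) Let $e$ be a unit vector, $\xi=p\cdot e$, and let $m$ be a median of $\xi$ with respect to $\mu$. Then $|m|\leq1$, because $\xi$ has mean zero and variance one. On $\Gamma$ we have $\xi^{2}-k\leq2v/K$, so that
$$
|\xi|\,|\xi-m|\leq\sqrt k\,|\xi-m|+(|\xi|-\sqrt k)_{+}(|\xi|+\sqrt k)\leq\sqrt k\,|\xi-m|+2v/K.
$$
As $\int\xi(\xi-m)\,d\mu=1$, it follows that $\int|\xi-m|\,d\mu\geq r$. Take a function $\varphi$ with $0\leq\varphi\leq2$ and $\int\varphi\,d\mu=1$ which equals $2$ for $\xi>m$ and $0$ for $\xi<m$. Then
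$$
\int\xi\varphi\,d\mu=\int(\xi-m)(\varphi-1)\,d\mu=\int|\xi-m|\,d\mu\geq r,\qquad\int v\varphi\,d\mu\leq2.
$$
Averaging $p\cdot x-v(p)$ against $\varphi\,d\mu$ gives (ii) for $x=|x|e$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Since $w(t,x)\leq w(0,x)=o(|x|^{2})$, comparison in large balls shows that for $\lambda>0$ and $s<0$
\begin{equation}\label{upper}
w(s,\cdot)\leq\tfrac\lambda2|x|^{2}+\ell\quad\Longrightarrow\quad w(0,\cdot)\leq\tfrac\lambda2|x|^{2}+\ell+\Phi(\lambda I,s).
\end{equation}
Let $v_{s}(p)=\sup_{x}[p\cdot x-w(s,x)]$ and $v=v_{0}$. Let $k$ be the dimension of the convex set $\{v<\infty\}$.

\emph{Step 1: reduction to $k$ variables.} After rotating and subtracting a linear function, $w(0,\cdot)$ depends only on $x'=(x^{1},\dots,x^{k})$. For $t<0$ the function $w(t,x',\cdot)$ is convex and bounded above, so $w(t,\cdot)$ also depends only on $x'$. If $k=0$, then \eqref{upper} with $\lambda\downarrow0$ shows that $w$ is constant, and we are done.

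Suppose that $k\geq1$; we will reach a contradiction. As a function of $(t,x')$, $w$ is a $\Phi$-solution for the restriction of $\Phi$ to $k\times k$ matrices. To see this, add $\pm\eta|x-x'|^{2}$ to the comparison function and let $\eta\downarrow0$. From now on we work in $\bR^{k}$.

Subtract a constant so that $w(0,0)=-1$. Then $v\geq1$, and the growth condition gives $v\geq c(1+|p|^{q})$. After the admissible transformations of $w$ listed above, $v$ has properties (i) and (ii) of Lemma \ref{lem-mu}. Note that still
\begin{equation}\label{tip}
w(0,0)=-\inf v\leq0.
\end{equation}

\emph{Step 2: the supporting planes move slowly.} Fix $s<0$ and set $\Phi_{1}=\Phi(2K^{-1}I,s)$. Take any $x_{0}$. We have $v_{s}\geq v\geq V$ and $v_{s}(p)\geq p\cdot x_{0}-w(s,x_{0})$. Hence
$$
v_{s}(p)\geq\tilde V(p):=\tfrac12\big[V(p)+p\cdot x_{0}-w(s,x_{0})\big].
$$
Thus $w(s,\cdot)$ lies below the Legendre transform of $\tilde V$, which is a quadratic polynomial with Hessian $2K^{-1}I$. By \eqref{upper} we get $v\geq\tilde V-\Phi_{1}$. For $p\in\Gamma$ this means that
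$$
w(s,x_{0})\geq p\cdot x_{0}-v(p)-2\Phi_{1}.
$$
By Lemma \ref{lem-mu} (ii) and monotonicity in $t$,
\begin{equation}\label{cone}
w(t,x)\geq r|x|-2-2\Phi_{1},\qquad s\leq t\leq0.
\end{equation}

\emph{Step 3: the tip moves fast.} By \eqref{Phi} we can choose $s$ so that
$$
\Phi_{2}:=\Phi(8K^{-1}I,s)=r^{2}K/16.
$$
Since $\Phi(\cdot,s)$ is convex and vanishes at zero, $\Phi_{2}\geq4\Phi_{1}$. Let $R=rK/8$ and
$$
P(t,x)=4K^{-1}|x|^{2}-2-2\Phi_{1}+\Phi_{2}-\Phi(8K^{-1}I,t).
$$
We have $4K^{-1}|x|^{2}\leq r|x|$ in $B_{R}$ and $4K^{-1}R^{2}+\Phi_{2}=rR$. So \eqref{cone} gives $w\geq P$ on $\partial'((s,0)\times B_{R})$. Consequently
$$
w(0,0)\geq-2-2\Phi_{1}+\Phi_{2}\geq-2+r^{2}K/32.
$$
But $r^{2}K=68(1-2/K)^{2}>64$, which contradicts \eqref{tip}. The theorem is proved.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

In the first two lemmas $F=F(u'',t)$ is smooth and satisfies $({\rm H}_{1})$ and $({\rm H}_{2})$, and $u$ is a smooth solution of
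\begin{equation}\label{frozen}
\partial_{t}u=F(D^{2}u,t).
\end{equation}
The first lemma is Bernstein's well-known estimate (cf. \cite{Ko02} and \cite[Chapter 9]{CC95}).

\begin{lemma}\label{bern}
If \eqref{frozen} holds in $\bar Q_{R}$, then in $Q_{R/2}$, with $N=N(d,\delta)$,
$$
R|Du|\leq N\sup_{Q_{R}}|u|,\qquad R^{2}D^{2}u\geq-NI\sup_{Q_{R}}|u|.
$$
\end{lemma}

\begin{proof}
Let $R=1$, $|\xi|=1$, and $L=F_{u''_{ij}}(D^{2}u,t)D_{ij}-\partial_{t}$. Then $Lu_{\xi}=0$ and, by convexity, $Lu\geq0$ and $Lu_{\xi\xi}\leq0$. Take for $(h,H)$ one of the pairs
$$
\big(|u_{\xi}|,\ (u+\sup|u|)^{2}\big),\qquad\big((u_{\xi\xi})_{-},\ u_{\xi}^{2}\big).
$$
Where $h>0$, we have $LH\geq2\delta h^{2}$ and $L(\zeta^{2}h^{2})\geq-Nh^{2}$ for a cutoff function $\zeta$. So for large $N_{1}$ the function $\zeta^{2}h^{2}+N_{1}H$ has no interior maximum at which $h>0$, and $\zeta^{2}h^{2}\leq N_{1}\sup H$. Use the first pair in $Q_{1}$ and then the second in $Q_{3/4}$.
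\end{proof}

\begin{lemma}\label{decay}
If \eqref{frozen} holds in $\bar Q_{1}$, then for $r\in(0,1]$
$$
\omega(r):=r^{-1-\alpha_{0}}\min_{\ell}\sup_{Q_{r}}|u-\ell|\leq N(d,\delta)\sup_{Q_{1}}|u|.
$$
\end{lemma}

\begin{proof}
Otherwise there are operators and solutions $u_{n}$ with $|u_{n}|\leq1$ and $M_{n}:=\sup_{r}\omega_{n}(r)\to\infty$. Each $M_{n}$ is finite since $u_{n}$ is smooth. Choose $r_{n}$ with $\omega_{n}(r_{n})\geq M_{n}/2$, so that $r_{n}\to0$. Let $\ell_{n}$ be a minimizer for the radius $r_{n}$, and set
$$
w_{n}(t,x)=\frac{(u_{n}-\ell_{n})(r_{n}^{2}t,r_{n}x)}{M_{n}r_{n}^{1+\alpha_{0}}}.
$$
These functions solve \eqref{frozen} with operators $F_{n}$ satisfying $({\rm H}_{1})$ and $({\rm H}_{2})$. Their uniform distance on $Q_{1}$ from the affine functions of $x$ is at least $1/2$. Comparing the minimizers at consecutive dyadic radii, we find that
$$
\sup_{Q_{R}}|w_{n}|\leq NR^{1+\alpha_{0}},\qquad1\leq R\leq1/(2r_{n}).
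$$

By the Krylov--Safonov theorem a subsequence of $w_{n}$ converges locally uniformly in $(-\infty,0]\times\bR^{d}$ to a function $w$. The functions $\int_{t}^{0}F_{n}(u'',s)\,ds$ are locally Lipschitz continuous uniformly in $n$, so we may assume that they converge to some $\Phi$. This $\Phi$ has the properties required in Section \ref{sec2}, because $\Phi(u'',t)\geq\delta|t|\tr u''$ for $u''\geq0$. By the maximum principle for $w_{n}$, the limit $w$ is a $\Phi$-solution.

Lemma \ref{bern} gives $D^{2}w_{n}\geq-NR^{\alpha_{0}-1}I$ in $Q_{R/2}$, and then $\partial_{t}w_{n}\geq-NR^{\alpha_{0}-1}$ by the equation. Letting $n\to\infty$ and then $R\to\infty$, we see that $w$ is convex in $x$ and nondecreasing in $t$. By Theorem \ref{liouville} it is an affine function of $x$, which is a contradiction.
\end{proof}

Now we return to general $F$. No $L_{p}$-estimates of second derivatives are available for the frozen equation, so we regularize its solution in two different ways.

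\begin{lemma}\label{approx}
For any $\eps>0$ there is $\theta=\theta(\eps,d,\delta)>0$ with the following property. Let $F$ satisfy $({\rm H}_{1})$, let $\bar F$ and $\beta$ be as in Assumption \ref{vmo} for the cylinder $Q_{1}$, and let $u\in W^{1,2}_{d+1}(Q_{1})$ solve \eqref{eq} with $|u|\leq1$ and $\|f\|_{L_{d+1}(Q_{1})}\leq\theta$. Then in $\bar Q_{1/2}$ there is a smooth solution $w$ of an equation of type \eqref{frozen} such that $|w|\leq1$ and $|u-w|\leq\eps$.
\end{lemma}

\begin{proof}
Mollify $\bar F$ in $(u'',t)$ and subtract the value at $u''=0$. This gives a smooth operator $\hat F$ satisfying $({\rm H}_{1})$ and $({\rm H}_{2})$. The radius of mollification will be fixed at the end. Let $w$ solve $\partial_{t}w=\hat F(D^{2}w,t)$ in $Q_{3/4}$ with $w=u$ on $\partial'Q_{3/4}$. Then $|w|\leq1$.

By the Krylov--Safonov theorem and the usual barriers, $u$ and $w$ have a modulus of continuity in $\bar Q_{3/4}$ depending only on $d$ and $\delta$. Hence $|u-w|\leq\eps/4$ on $\partial'Q_{\rho}$ for some $\rho\in(1/2,3/4)$. Let $\rho'=(\rho+3/4)/2$. By Lemma \ref{bern}, $|Dw|\leq N_{1}$ and $D^{2}w\geq-N_{1}I$ in $Q_{\rho'}$. Here $\rho$ and $N_{1}$, as well as $\eta$ and $N_{2}$ below, depend only on $\eps,d,\delta$.

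Let $w^{+}$ be the mollification of $w$ in $x$ of radius $\eta$, and let
$$
w^{-}(t,x)=\max_{|y|\leq\rho'}\big[w(t,y)-|x-y|^{2}/(2\eta)\big].
$$
Choose $\eta$ so small that in $Q_{\rho}$ we have $|w^{\pm}-w|\leq\eps/4$ and the maximum is attained at interior points. By Jensen's inequality,
$$
\partial_{t}w^{+}\geq\hat F(D^{2}w^{+},t),\qquad|D^{2}w^{+}|\leq N_{2}.
$$
The function $w^{-}$ is Lipschitz continuous, and it is semiconvex in $x$. Let $M(t,x)$ be the Hessian of $w$ at the maximizing point, which is unique for almost all $(t,x)$. Then $-N_{1}I\leq M\leq\eta^{-1}I$, so we may assume that $|M|\leq N_{2}$. A translate of $w$ minus a constant touches $w^{-}$ from below at $(t,x)$. Therefore
$$
\partial_{t}w^{-}=\hat F(M,t)\quad\text{a.e.},\qquad D^{2}w^{-}\geq M\quad\text{in the sense of distributions}.
$$

Fix $\hat F$ so that $\hat\beta(t):=\sup_{|u''|\leq N_{2}}|\hat F-\bar F|$ has norm at most $\theta$ in $L_{d+1}(Q_{1})$. Then $|F-\hat F|\leq N_{2}\beta+\hat\beta$ for $|u''|\leq N_{2}$. So $w^{+}$ is a supersolution of \eqref{eq} up to the error $N_{2}\beta+\hat\beta+|f|$. The mollifications of $w^{-}$ are subsolutions up to the same error and a term that tends to zero in $L_{d+1}$, since $M$ is bounded. As $\beta\leq N(d,\delta)$, the error is small in $L_{d+1}$ together with $\theta$. For small $\theta$ Aleksandrov's estimate yields $w^{-}-3\eps/4\leq u\leq w^{+}+3\eps/4$ in $Q_{\rho}$. The lemma is proved.
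\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{decay}, the function $w$ from Lemma \ref{approx} differs from some $\ell$ by at most $N_{0}\lambda^{1+\alpha_{0}}$ in $Q_{\lambda}$, $\lambda\leq1/2$, where $N_{0}=N_{0}(d,\delta)$. Let $\alpha_{1}=1/(70d^{2})<\alpha_{0}$. Fix $\lambda$ with $2N_{0}\lambda^{1+\alpha_{0}}\leq\lambda^{1+\alpha_{1}}$, and take $\theta$ from Lemma \ref{approx} with $\eps=\lambda^{1+\alpha_{1}}/2$.

Pick a point of $Q_{1/2}$ and move it to the origin. After a dilation and a division of $u$ by a constant, we may assume that $R_{0}=1$, $|u|\leq1$ in $Q_{1}$, and $|Q_{1}|^{1/(d+1)-1/p}\|f\|_{L_{p}(Q_{1})}\leq\theta$. We claim that there are affine functions $\ell_{n}$ such that
$$
\sup_{Q_{\lambda^{n}}}|u-\ell_{n}|\leq\lambda^{n(1+\alpha)},\qquad n=0,1,\dots
$$
Take $\ell_{0}=0$. If $\ell_{n}$ is found, then $\lambda^{-n(1+\alpha)}(u-\ell_{n})(\lambda^{2n}t,\lambda^{n}x)$ satisfies the hypotheses of Lemma \ref{approx}. Indeed, $({\rm H}_{1})$, $({\rm H}_{2})$, and Assumption \ref{vmo} are invariant under this scaling, and the $L_{p}$-norm of the free term does not increase because $1-\alpha\geq(d+2)/p$. The choice of $\lambda$ and $\eps$ then provides $\ell_{n+1}$.

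These approximations at all points of $Q_{1/2}$ imply \eqref{main} by Campanato's characterization of H\"older spaces. The theorem is proved.
\end{proof}

\section{Degenerate flows in $\bR^{2}$ and formation of corners}\label{sec4}

From now on $d=2$ and points of the plane are written as $z=(x,y)$. The letter $f$ denotes initial data. These are convex functions such that
\begin{equation}\label{growth}
f(z)\leq K+|z|^{2}/10
\end{equation}
for some constant $K$. Convergence of functions is understood as locally uniform.

Let $W$ be a two-dimensional Wiener process and $\Pi=\operatorname{diag}(0,1)$. For $A\in\{I,\Pi\}$ and $c,T\geq0$ define
$$
\sfP(A,c,T)f(z)=\sup_{\tau\leq T}E\big[f(z+AW_{\tau})-c\tau/2\big],
$$
where $\tau$ ranges over stopping times. These operators are monotone and preserve convexity. They also preserve \eqref{growth}, with a new $K$. By Jensen's inequality, $\sfP(\Pi,0,T)$ is the convolution in $y$ with the Gaussian density of variance $T$.

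If $c\geq1/2$ and $T\to\infty$, then $\sfP(\Pi,c,T)f$ increases to the function $\sfV_{c}f$ given by
\begin{equation}\label{env}
\sfV_{c}f(x,y)-\tfrac c2y^{2}=\max_{\nu}\int\big[f(x,y')-\tfrac c2y'^{2}\big]\,\nu(dy').
\end{equation}
Here $\nu$ ranges over probability measures with mean $y$, and it suffices to take those with at most two atoms, which are the exit distributions from intervals. The right-hand side of \eqref{env} is the concave envelope in $y$. In particular, $D_{yy}\sfV_{c}f\leq c$. By \eqref{growth}, the maximizing measures have uniformly bounded supports when $z$ is bounded. Hence, on a set of functions with a common $K$, $\sfV_{c}f$ depends continuously on $(c,f)$. The operators $\sfP(A,c,T)$ are continuous there as well, since $|W_{\tau}|^{2}$, $\tau\leq T$, are uniformly integrable.

Denote by $\sfG_{s}$ the convolution with the Gaussian density of covariance $sI$. A supremum of averages does not exceed the average of the suprema, so
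\begin{equation}\label{comm}
\sfP(A,c,T)\sfG_{s}f\leq\sfG_{s}\sfP(A,c,T)f.
\end{equation}
The degenerate flows are approximated by uniformly parabolic ones as follows.

\begin{lemma}\label{sandwich}
Let $\kappa>0$, $|\rho|\leq\kappa$, and let $u$ be the solution of at most quadratic growth of
\begin{equation}\label{real}
\partial_{t}u=\tfrac\kappa2\Delta u+\tfrac12\big(\tr(AD^{2}u)-c-\rho D_{xy}u\big)_{+},\qquad u(0,\cdot)=f.
\end{equation}
Then $u$ is convex in $z$, and
$$
\sfP(A,c,t)f\leq u(t,\cdot)\leq\sfG_{2\kappa t}\sfP(A,c,t)f.
$$
\end{lemma}

\begin{proof}
This is a uniformly parabolic Bellman equation with constant coefficients. Its solution is classical for $t>0$. It is the value function of a control problem \cite{Kr80}, hence a supremum of convex functions of $z$. Thus $|D_{xy}u|\leq\Delta u/2$, and with $G(u'')=\frac12(\tr(Au'')-c)_{+}$ we have
$$
G(D^{2}u)\leq\partial_{t}u\leq G(D^{2}u)+\kappa\Delta u.
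$$
The first inequality and It\^o's formula give the lower bound.

By the dynamic programming principle, $w(t,\cdot)=\sfP(A,c,t)f$ satisfies $\partial_{t}w\geq0$ and $2\partial_{t}w\geq\tr(AD^{2}w)-c$ in the sense of distributions. These inequalities are linear. Therefore $\bar w=\sfG_{2\kappa t}w$ satisfies $\partial_{t}\bar w\geq G(D^{2}\bar w)+\kappa\Delta\bar w$, and the upper bound follows from the maximum principle.
\end{proof}

Next we introduce the class of data which our construction will reproduce. For $\eps>0$ and $\mu\in[0,1]$ let
$$
a_{\mu}(x)=\tfrac12(x_{+}^{2}+\mu x^{2}),\qquad U_{\mu}(z)=|y|+\eps a_{\mu}(x).
$$
Let $\cC_{\eps}$ be the set of convex functions $f$ such that, for some $\mu\in[0,1]$,
\begin{equation}\label{class}
|f-U_{\mu}|\leq\eps^{2}\quad\text{in }B_{1/\eps},\qquad f\leq|y|+\eps(1+4|z|^{2})\quad\text{in }\bR^{2}.
\end{equation}
This set is compact and contains all $U_{\mu}$.

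The first operation couples the variables $x$ and $y$. To describe its effect, write $(X_{t},Y_{t})=z+W_{t}$, let $\eta$ be the exit time of $Y$ from $(-1,1)$, and set
$$
\Psi_{\mu}(z)=Ea_{\mu}(X_{\eta}),\qquad B(y)=\tfrac12(1+y^{2})-\tfrac12(|y|-1)_{+}^{2}.
$$

\begin{lemma}\label{expand}
Let $\eps_{n}\to0$ and let $f_{n}\in\cC_{\eps_{n}}$ satisfy \eqref{class} with $\mu_{n}\to\mu$. Put
$$
g_{n}=\sfP(I,1,1/\eps_{n})f_{n},\qquad h_{n}=\eps_{n}^{-1}\big[g_{n}-\tfrac12(1+y^{2})\big].
$$
Then

(i) $h_{n}(z)\leq17+4x^{2}-\big((2\eps_{n})^{-1}-16\big)(|y|-1)_{+}^{2}$ for large $n$;

(ii) if $z_{n}\to z$ and $|y|\leq1$, then $\limsup h_{n}(z_{n})\leq\Psi_{\mu}(z)$;

(iii) if $|y|\leq1$, then $h_{n}(z)\to\Psi_{\mu}(z)$.

Moreover, $g_{n}\to B(y)$, and for large $n$ the $g_{n}$ satisfy \eqref{growth} with an absolute constant $K$.
\end{lemma}

\begin{proof}
Let $b_{n}=(f_{n}-|y|)/\eps_{n}$. Then $b_{n}\to a_{\mu}$ and $b_{n}\leq1+4|z|^{2}$. Since $E\tau=EY_{\tau}^{2}-y^{2}=EX_{\tau}^{2}-x^{2}$, we have
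$$
h_{n}(z)=\sup_{\tau\leq1/\eps_{n}}E\big[b_{n}(X_{\tau},Y_{\tau})-(2\eps_{n})^{-1}(|Y_{\tau}|-1)^{2}\big].
$$
Also $E(X_{\tau}^{2}+Y_{\tau}^{2})\leq x^{2}+4+4E(|Y_{\tau}|-1)^{2}$. Thus the expectation under the supremum is at most
\begin{equation}\label{pen}
17+4x^{2}-\big((2\eps_{n})^{-1}-16\big)E(|Y_{\tau}|-1)^{2},
\end{equation}
and (i) follows by Jensen's inequality.

In (ii) we may assume that $h_{n}(z_{n})$ is bounded below. Let $\tau_{n}$ be $1/n$-optimal for the process starting at $z_{n}$, and let $\eta_{n}$ be its exit time from the strip. By \eqref{pen}, $E(|Y_{\tau_{n}}|-1)^{2}\to0$. Hence $E\tau_{n}$ and $E\eta_{n}$ both tend to $1-y^{2}$, and
$$
E(\eta_{n}-\tau_{n})_{+}=E(1-Y_{\tau_{n}}^{2})I_{\tau_{n}<\eta_{n}}\to0.
$$
It follows that $E|\tau_{n}-\eta_{n}|\to0$, so $z_{n}+W_{\tau_{n}}\to z+W_{\eta}$ in mean square. Fatou's lemma gives (ii).

For the lower bound in (iii) take $\tau=\eta\wedge\eps_{n}^{-1}$. The variables $\eta$ and $\sup_{t\leq\eta}|W_{t}|$ have exponential tails, and $f_{n}\geq-N(1+|z|)$ by convexity. So the penalty term and the region outside $B_{1/\eps_{n}}$ make vanishing contributions. The last assertions follow from (i), (iii), and $g_{n}\geq f_{n}$.
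\end{proof}

Write $\Psi=\Psi_{0}$, so that $\Psi_{\mu}=\Psi+\frac\mu2(x^{2}+1-y^{2})$ for $|y|\leq1$. The function $\Psi$ is harmonic in the strip and even in $y$. Its derivative $\Psi_{xx}=P(X_{\eta}>0)$ is the harmonic measure of the right half of the boundary. For $x<0$ we thus have $\Psi(x,\pm1)=0$ and
$$
-\Psi_{yy}(x,y)=\frac1\pi\arctan\frac{\cos(\pi y/2)}{\sinh(\pi|x|/2)}.
$$
This is strictly decreasing in $|y|$. So $\Psi_{y}/y$ is strictly increasing in $|y|$, that is, $\Psi$ is a strictly convex function of $y^{2}$. Therefore
\begin{equation}\label{triple}
\Psi(x,y)<(1-y^{2})\Psi(x,0),\qquad x<0,\quad0<|y|<1.
\end{equation}
Also $\Psi_{x}(x,0)=E(X_{\eta})_{+}>0$.

The second operation makes a corner. The reason is \eqref{triple}: the maximizing measure in \eqref{env} jumps from $\frac12(\delta_{-1}+\delta_{1})$ to $\delta_{0}$ as $x$ increases. For $f\in\cC_{\eps}$ fix a number $\mu$ as in \eqref{class} and put
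\begin{equation}\label{c}
\gamma=\mu+2\Psi(-1,0),\qquad c=1-\eps\gamma.
\end{equation}
By $D^{\pm}_{x}$ we denote the one-sided derivatives.

\begin{lemma}\label{corner}
Let $\eps$ be sufficiently small, $f\in\cC_{\eps}$, and $g=\sfV_{c}\sfP(I,1,1/\eps)f$. Then there is $x_{0}\in(-2,0)$ such that
$$
J(y):=D_{x}^{+}g(x_{0},y)-D_{x}^{-}g(x_{0},y)>0\qquad\text{for }|y|<1/2.
$$
\end{lemma}

\begin{proof}
It suffices to prove the assertion for all large $n$ in the setting of Lemma \ref{expand}. Let $q_{n}=h_{n}-\frac{\gamma_{n}}2(1-y^{2})$. This function is convex in $x$. By \eqref{env}, $\sfV_{c_{n}}g_{n}(x,0)$ equals a constant plus $\eps_{n}k_{n}(x)$, where
$$
k_{n}(x)=\max_{\nu}\int q_{n}(x,y)\,\nu(dy)
$$
and $\nu$ has mean zero and at most two atoms. For $|y|\leq1$ the limit of $q_{n}$ is
$$
q(x,y)=\tfrac\mu2x^{2}+\Psi(x,y)-(1-y^{2})\Psi(-1,0).
$$

Let $x'_{n}\to x'\in(-2,0)$ and let $\nu_{n}$ be maximizing measures at $x'_{n}$. By Lemma \ref{expand} (iii) and convexity, $k_{n}(x_{n}')$ is bounded below, and then by (i) we have $\int(|y|-1)_{+}^{2}\,d\nu_{n}\to0$. So a subsequence of $\nu_{n}$ converges weakly to a measure $\nu$ on $[-1,1]$ with mean zero and at most two atoms. By (i) and (ii),
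\begin{equation}\label{usc}
\limsup\int q_{n}(x,y)\,\nu_{n}(dy)\leq\int q(x,y)\,\nu(dy)\qquad\text{for every }x.
\end{equation}
Together with (iii) and \eqref{triple}, this shows that on $(-2,0)$ the convex functions $k_{n}$ converge to
$$
k(x)=\tfrac\mu2x^{2}+\big(\Psi(x,0)-\Psi(-1,0)\big)_{+}.
$$
At $x=-1$ the one-sided derivatives of $k$ are $-\mu$ and $-\mu+m$, where $m=\Psi_{x}(-1,0)>0$. Let $p_{*}=-\mu+m/2$. There are points $x_{n}\to-1$ at which $p_{*}$ is a subgradient of $k_{n}$.

Now take any $x'_{n}\in(x_{n}-1/n,x_{n})$ and maximizing measures $\nu_{n}$ at $x_{n}'$. Let $p_{n}$ be a subgradient at $x'_{n}$ of $x\mapsto\int q_{n}(x,y)\,\nu_{n}(dy)$. It is also a subgradient of $k_{n}$, so the $p_{n}$ are bounded and $p_{n}\leq p_{*}$. For any limit point $(\nu,p)$ of $(\nu_{n},p_{n})$, \eqref{usc} gives
$$
\int q(x,y)\,\nu(dy)\geq k(-1)+p(x+1),\qquad-2<x<0.
$$
Taking $x=-1$ and using \eqref{triple}, we see that equality holds at this point and that $\nu$ is supported in $\{0,\pm1\}$. Hence either $\nu=\delta_{0}$ and $p=-\mu+m$, or $\nu=\frac12(\delta_{-1}+\delta_{1})$ and $p=-\mu$. The first case is excluded by $p\leq p_{*}$.

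Since the $x'_{n}$ were arbitrary, we obtain two conclusions for large $n$. First,
$$
D_{x}^{-}k_{n}(x_{n})<p_{*}\leq D_{x}^{+}k_{n}(x_{n}),
$$
so $J(0)>0$ with $x_{0}=x_{n}$. Second, the envelope $g(x,y)-\frac c2y^{2}$ is affine in $y\in[-1/2,1/2]$ for $x$ slightly less than $x_{0}$, and by continuity for $x=x_{0}$. This envelope is concave in $y$ for all $x$. Therefore
$$
J(y)=\lim_{t\downarrow0}t^{-1}\big[g(x_{0}+t,y)+g(x_{0}-t,y)-2g(x_{0},y)\big]
$$
is concave on $[-1/2,1/2]$. Being nonnegative and positive at $0$, it is positive in the interior. The lemma is proved.
\end{proof}

The last two operations spread the corner along the whole line $x=x_{0}$ and put a jump of $D_{yy}$ on this line. The function $B(y)-y^{2}/4$ attains its maximum only at $\pm2$, and $B''=0$ for $|y|>1$. So we can fix $s_{0}>0$ such that, with $\sfH=\sfP(\Pi,0,s_{0})$ and $B_{0}=\sfH B$,
\begin{equation}\label{s0}
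B_{0}''<1/4\ \text{ on }[3/2,3],\qquad\operatorname{argmax}\big(B_{0}(y)-y^{2}/4\big)\subset\{3/2<|y|<3\}.
\end{equation}
With $c$ from \eqref{c}, define
$$
\sfS=\sfV_{1/2}\,\sfH\,\sfV_{c}\,\sfP(I,1,1/\eps).
$$

\begin{lemma}\label{blowup}
Let $\eps$ be sufficiently small and $f\in\cC_{\eps}$. Then there are a point $z_{*}\in(-2,0)\times(0,3)$, an affine function $\ell$, and numbers $k>0$, $\lambda\in(0,2\sqrt\eps]$, $\mu'\in[0,1]$ such that, with
$$
\Lambda_{\sigma}z=(\sigma^{2}y/k,\,-\sigma\lambda x),\qquad\sfZ_{\sigma}w(z)=\sigma^{-2}(w-\ell)(z_{*}+\Lambda_{\sigma}z),
$$
we have $\sfZ_{\sigma}\sfS f\to U_{\mu'}$ as $\sigma\downarrow0$.
\end{lemma}

\begin{proof}
Take $g$ and $x_{0}$ from Lemma \ref{corner}, and let $\phi(y)=\sfH g(x_{0},y)$. The functions $k_{\pm}(y)=D_{x}^{\pm}\sfH g(x_{0},y)$ are continuous, and $k_{+}-k_{-}=\sfH J>0$. By Dini's theorem, locally uniformly in $y$,
\begin{equation}\label{dini}
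\sfH g(x_{0}+x,y)=\phi(y)+xk_{\pm}(y)+o(|x|)\qquad\text{as }\pm x\downarrow0.
\end{equation}

Let $l$ be a supporting line at $0$ of the concave envelope of $\phi-y^{2}/4$, and let $y_{0}$ be the largest point where $l$ touches $\phi-y^{2}/4$. Then $y_{0}\geq0$ and the envelope equals $l$ on $[0,y_{0}]$. As $\eps\to0$, Lemma \ref{expand} gives $g\to\sfV_{1}B=B$, uniformly in $f$. Hence $\phi\to B_{0}$ locally in $C^{2}$, and $l$ tends to the constant $\max(B_{0}-y^{2}/4)$. By \eqref{s0}, for small $\eps$,
$$
3/2<y_{0}<3,\qquad b:=\phi''(y_{0})\in[0,1/4].
$$

The function $\phi-y^{2}/4$ is strictly concave near $y_{0}$. To the right of $y_{0}$ it lies strictly below $l$, at a distance that grows quadratically. Therefore its tangent lines at points slightly to the right of $y_{0}$ are global majorants, and it coincides there with its envelope. Consequently
\begin{equation}\label{jump}
\sfS f(x_{0},y_{0}+y)=\phi(y_{0})+\phi'(y_{0})y+\tfrac14y_{-}^{2}+\tfrac b2y_{+}^{2}+o(y^{2}).
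\end{equation}

Let $z_{*}=(x_{0},y_{0})$. A maximizing measure in formula \eqref{env} for $\sfS f(z_{*})$ has mean $y_{0}$ and is supported on the contact set of $l$, which lies in $(-\infty,y_{0}]$. So it equals $\delta_{y_{0}}$. Hence the maximizing measures at $z$ tend to $\delta_{y_{0}}$ as $z\to z_{*}$. The difference $\sfS f(x_{0}+x,y)-\sfS f(x_{0},y)$ lies between the integrals of $\sfH g(x_{0}+x,\cdot)-\phi$ against the maximizing measures at $(x_{0},y)$ and at $(x_{0}+x,y)$. By \eqref{dini},
\begin{equation}\label{kink}
\sfS f(x_{0}+x,y)-\sfS f(x_{0},y)=xk_{\pm}(y_{0})+o(|x|)\qquad\text{as }\pm x\downarrow0,\ y\to y_{0}.
\end{equation}

Now take $\ell$ with $\ell(z_{*})=\phi(y_{0})$ and gradient $\big(\frac12(k_{+}+k_{-})(y_{0}),\phi'(y_{0})\big)$, and set
$$
k=\tfrac12(k_{+}-k_{-})(y_{0}),\qquad\lambda^{2}=\frac{\eps}{1/2-b},\qquad\mu'=\frac b{1/2-b}.
$$
The assertion follows from \eqref{jump} and \eqref{kink}.
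\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec5}

Fix $\eps\leq1/64$ for which Lemmas \ref{corner} and \ref{blowup} hold and $c\geq1/2$, and write $\cC=\cC_{\eps}$. By a \emph{cycle} with parameters $(c,T,\kappa)$ we mean the successive solution of four equations \eqref{real}, in which the matrix, the threshold, and the duration are
$$
(I,1,1/\eps),\qquad(\Pi,c,T),\qquad(\Pi,0,s_{0}),\qquad(\Pi,1/2,T).
$$
In each of them $\rho$ may be any number with $|\rho|\leq\kappa$. The length of the cycle is $T'=1/\eps+s_{0}+2T$.

\begin{lemma}\label{step}
Let $f\in\cC$, and take $c$ from \eqref{c} and $\sfZ_{\sigma}$ from Lemma \ref{blowup}. For every sufficiently small $\sigma$ there exist $T,\kappa_{0}>0$ and a neighborhood $\cN$ of $f$ in $\cC$ with the following property. If $w$ is the result of a cycle with parameters $(c,T,\kappa)$, $\kappa\leq\kappa_{0}$, and initial data $\tilde f\in\cN$, then $\sfZ_{\sigma}w\in\cC$.
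\end{lemma}

\begin{proof}
Let $\sfS_{T}$ be the composition of the four operators $\sfP$ of the cycle. Then $\sfS_{T}f$ increases to $\sfS f$ as $T\to\infty$. By Lemma \ref{sandwich} and \eqref{comm}, $w$ is convex and
$$
\sfS_{T}\tilde f\leq w\leq\bar w:=\sfG_{2\kappa_{0}T'}\sfS\tilde f.
$$
We require that $2\kappa_{0}T'\leq1$. Then $\bar w$ satisfies \eqref{growth} with an absolute constant, and $D_{yy}\bar w\leq1/2$.

Let $R\geq1/\eps$ be a number to be chosen depending only on $f$. By Lemma \ref{blowup}, $|\sfZ_{\sigma}\sfS f-U_{\mu'}|\leq\eps^{2}/2$ in $B_{R}$ for small $\sigma$. Given such a $\sigma$, choose successively $T$ large, $\kappa_{0}$ small, and $\cN$ small, so that both $\sfZ_{\sigma}\sfS_{T}\tilde f$ and $\psi:=\sfZ_{\sigma}\bar w$ differ from $U_{\mu'}$ by at most $\eps^{2}$ in $B_{R}$. Then $\sfZ_{\sigma}w$ satisfies the first condition in \eqref{class}, and it satisfies the second one in $B_{R}$.

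It remains to estimate $\psi$ outside $B_{R}$. This function is convex and $D_{xx}\psi\leq\lambda^{2}/2\leq2\eps$. Its closeness to $U_{\mu'}$ gives $\psi(0)\leq1$ and $|D_{x}\psi(0)|\leq1$. Hence
$$
\psi(2x,0)\leq1+2|x|+4\eps x^{2}.
$$
The convex function $t\mapsto(\bar w-\ell)(z_{*}+(t,0))$ is at most $\sigma^{2}$ at $t=0$ and at most $N(1+t^{2})$ everywhere. So it is at most $\sigma^{2}+2N(|t|+t^{2})$, and
$$
\psi(0,y)\leq1+N_{1}(|y|+\sigma^{2}y^{2}),
$$
where $N_{1}$ depends only on $f$. By convexity,
$$
\psi(z)\leq\tfrac12\psi(2x,0)+\tfrac12\psi(0,2y)\leq1+(1+N_{1})|z|+2\eps x^{2}+2N_{1}\sigma^{2}y^{2}.
$$
This is at most $4\eps|z|^{2}$ for $|z|\geq R$, provided that $R$ is large and $N_{1}\sigma^{2}\leq\eps$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: finitely many rules.} Call the data $(\cN,c,T,\sfZ_{\sigma})$ from Lemma \ref{step} a \emph{rule}, and attach to it the numbers
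$$
\varrho=|\det\Lambda_{\sigma}|^{1/2}=(\sigma^{3}\lambda/k)^{1/2},\qquad e=\log(k\lambda/\sigma).
$$
Since $\frac32(1+\alpha)>2$, for each $f$ and all small $\sigma$ we have
\begin{equation}\label{gain}
\varrho\leq1/2,\qquad\sigma^{2}\geq2\varrho^{1+\alpha},\qquad e\geq0.
\end{equation}
By compactness there is a finite list of rules satisfying \eqref{gain} whose neighborhoods cover $\cC$. Since $e\to\infty$ as $\sigma\downarrow0$, there is a second such list in which every $e$ is larger than all those in the first list. Fix one $\kappa>0$ that serves all rules of both lists. Below, $N$ denotes constants depending only on the two lists and $\kappa$.

\emph{Step 2: the iteration.} Start with $u(0,\cdot)=f_{0}=U_{0}$, $t_{0}=0$, $z_{0}=0$, $A_{0}=I$, $h_{0}=1$. Suppose that $u$ has been constructed up to time $t_{n}$ and that
\begin{equation}\label{ind}
u(t_{n},z_{n}+A_{n}z)=\ell_{n}(z)+h_{n}f_{n}(z),\qquad f_{n}\in\cC,
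\end{equation}
where $\ell_{n}$ is affine and $A_{n}$ is diagonal or antidiagonal. Let $r_{n}=|\det A_{n}|^{1/2}$. Choose a rule whose neighborhood contains $f_{n}$, from a list to be specified shortly. Let $v(t,z)$, $0\leq t\leq T'$, be the solution of its cycle with $\rho=0$ and initial data $f_{n}$. Define
$$
u(t_{n}+r_{n}^{2}t,z_{n}+A_{n}z)=\ell_{n}(z)+h_{n}v(t,z).
$$
By Lemma \ref{step}, \eqref{ind} holds for $n+1$ with $f_{n+1}=\sfZ_{\sigma}v(T',\cdot)$ and
$$
t_{n+1}=t_{n}+r_{n}^{2}T',\quad z_{n+1}=z_{n}+A_{n}z_{*},\quad A_{n+1}=A_{n}\Lambda_{\sigma},\quad h_{n+1}=\sigma^{2}h_{n}.
$$

Let $\chi_{n}$ be the logarithm of the ratio of the length of the second column of $A_{n}$ to that of the first, and let $e_{n}$ be the number $e$ of the rule used at step $n$. Then $\chi_{n+1}=-\chi_{n}-e_{n}$, so that
$$
\chi_{n+2}=\chi_{n}+e_{n}-e_{n+1}.
$$
For even $n$ with $\chi_{n}\geq0$ we use the first list at step $n$ and the second list at step $n+1$. For even $n$ with $\chi_{n}<0$ we use them in the opposite order. Then $|\chi_{n}|\leq N$ for all $n$. Hence the matrices $C_{n}=A_{n}/r_{n}$ and their inverses are bounded.

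\emph{Step 3: the equation.} During each of the four stages of step $n$, with matrix $A$ and threshold $c$, the function $u$ satisfies $\partial_{t}u=F(D^{2}u,t)$, where
\begin{equation}\label{phys}
F(u'',t)=\tfrac\kappa2\tr(C_{n}^{*}u''C_{n})+\tfrac12\big(\tr(AC_{n}^{*}u''C_{n})-ch_{n}r_{n}^{-2}\big)_{+}.
\end{equation}
This operator has the required form and satisfies $({\rm H}_{1})$ with $\delta$ independent of $n$. By the Evans--Krylov theorem, applied also up to the initial time of each stage, $D^{2}u$ is continuous for $t>0$.

By \eqref{gain}, $r_{n}\leq2^{-n}$, so $t_{n}$ and $z_{n}$ converge to some $t_{\infty}$ and $z_{\infty}$. The maximum principle gives $0\leq u\leq N(1+|z|^{2})$ for $t<t_{\infty}$. By the Krylov--Safonov theorem $u$ extends continuously to $t=t_{\infty}$.

\emph{Step 4: the singularity.} Let $\xi_{n}$ be the second column of $A_{n}$, so that $|\xi_{n}|\leq Nr_{n}$. By \eqref{class}, \eqref{ind}, and \eqref{gain},
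\begin{equation}\label{second}
u(t_{n},z_{n}+\xi_{n})+u(t_{n},z_{n}-\xi_{n})-2u(t_{n},z_{n})\geq(2-4\eps^{2})h_{n}\geq2^{n}r_{n}^{1+\alpha}.
\end{equation}
Hence the $C^{\alpha}$-seminorms of $Du(t_{n},\cdot)$ are unbounded in every neighborhood of $z_{\infty}$. A translation taking $(t_{\infty},z_{\infty})$ to the origin and a parabolic dilation give (i), (ii), and the first part of (iii).

If $D^{2}u\in L_{p}(Q_{r})$, then $u\in W^{1,2}_{p}(Q_{r})$ by the equation. For $p>4/(1-\alpha)$ the parabolic embedding theorem would then make $Du$ H\"older continuous with exponent $\alpha$, which is false. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Use the two lists from the preceding proof with $\alpha=1/2$. Take a large number $L$. Repeat the iteration, but in place of \eqref{phys} use the operator in which $ch_{n}r_{n}^{-2}$ is replaced by $ch_{n}r_{n}^{-2}(1+u''_{12}/L)$. The off-diagonal entry of $C_{n}^{*}u''C_{n}$ is $\pm u''_{12}$, so this amounts to taking $\rho=\pm ch_{n}r_{n}^{-2}/L$ in \eqref{real}. All thresholds are at most one. Hence step $n$ can be performe, with the same bounds on the ellipticity, as long as $h_{n}r_{n}^{-2}\leq\kappa L$.

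By \eqref{gain} and the finiteness of the lists, $2^{n}\leq h_{n}r_{n}^{-2}\leq N^{n}$. We stop at the first $n=n(L)$ for which $h_{n}r_{n}^{-2}>\kappa L$. Then $n(L)\to\infty$ as $L\to\infty$.

The two traces in \eqref{phys} do not involve $u''_{12}$. Therefore, during step $j<n$, the function $w=xy+u/L$ satisfies $\partial_{t}w=\tilde F(D^{2}w,t)$, where
$$
\tilde F(u'',t)=\tfrac\kappa2\tr(C_{j}^{*}u''C_{j})+\tfrac12\big(\tr(AC_{j}^{*}u''C_{j})-ch_{j}r_{j}^{-2}L^{-1}u''_{12}\big)_{+}.
$$
This is a maximum of two linear operators and satisfies $({\rm H}_{1})$ with $\delta$ independent of $L$. Also $|w|\leq N(1+|z|^{2})$, $|z_{n}|\leq N$, and $t_{1}\leq t_{n}\leq N$.

By \eqref{class}, the second difference of $f_{n}$ with increment $(0,1)$ is at least $2-4\eps^{2}$ at the origin and at most $4\eps^{2}$ at $(0,2)$. Hence
$$
\osc_{B_{Nr_{n}}(z_{n})}D^{2}w(t_{n},\cdot)\geq\frac{h_{n}r_{n}^{-2}}{NL}\geq\frac\kappa N,
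$$
while $r_{n}\to0$ as $L\to\infty$. It remains to translate $(t_{n},z_{n})$ to the origin, make a fixed parabolic dilation, divide $w$ by a fixed constant, and let $L$ run through a sufficiently sparse sequence. The theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An04} B. Andrews, \emph{Fully nonlinear parabolic equations in two space variables}, arXiv:math/0402235.

\bibitem{Ca90} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990), 129--134.

\bibitem{CC95} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., Providence, RI, 1995.

\bibitem{Do20} H. Dong, \emph{Recent progress in the $L_{p}$ theory for elliptic and parabolic equations with discontinuous coefficients}, arXiv:2006.03966.

\bibitem{DKL} H. Dong, N. V. Krylov, and X. Li, \emph{On fully nonlinear elliptic and parabolic equations with VMO coefficients in domains}, St. Petersburg Math. J. 24 (2013), 39--69; arXiv:1008.3374.

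\bibitem{Ev82} L. C. Evans, \emph{Classical solutions of fully nonlinear, convex, second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982), 333--363.

\bibitem{FR26} X. Fern\'andez-Real, \emph{Bellman equations with sub-Lipschitz Hessians}, arXiv:2607.11618.

\bibitem{KW60} J. Kiefer and J. Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. 12 (1960), 363--366.

\bibitem{Ko02} J. Kovats, \emph{Real analytic solutions of parabolic equations with time-measurable coefficients}, Proc. Amer. Math. Soc. 130 (2002), 1055--1064.

\bibitem{Kru67} S. N. Kruzhkov, \emph{Nonlinear parabolic equations with two independent variables}, Trudy Moskov. Mat. Obshch. 16 (1967), 329--346.

\bibitem{Kr80} N. V. Krylov, \emph{Controlled diffusion processes}, Springer, New York, 1980.

\bibitem{Kr87} N. V. Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, Dordrecht, 1987.

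\bibitem{Kr07} N. V. Krylov, \emph{Parabolic and elliptic equations with VMO coefficients}, Comm. Partial Differential Equations 32 (2007), 453--475.

\bibitem{Kr14} N. V. Krylov, \emph{On $C^{1+\alpha}$ regularity of solutions of Isaacs parabolic equations with VMO coefficients}, arXiv:1211.4882.

\bibitem{Kr18} N. V. Krylov, \emph{$C^{1+\alpha}$-regularity of viscosity solutions of general nonlinear parabolic equations}, J. Math. Sci. 232 (2018), 403--427.

\bibitem{NV13} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solutions of Hessian elliptic equations in five dimensions}, J. Math. Pures Appl. 100 (2013), 769--784.

\bibitem{Si97} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem{Wa92} L. Wang, \emph{On the regularity theory of fully nonlinear parabolic equations. I, II}, Comm. Pure Appl. Math. 45 (1992), 27--76, 141--178.

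\end{thebibliography}

\end{document}
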